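# Gap Edit Distance via Quantum Queries: Optimal Bounds and an Exponential Speedup

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many quantum queries are needed to approximate edit distance. In the $(k,k^c)$-Gap Edit Distance problem, one must tell pairs of length-$n$ strings at distance at most $k$ from pairs at distance more than $k^c$. We determine the quantum query complexity for every $c\ge2$ and all $k$: it is $\tilde\Theta(\sqrt{n/k^c})$. We also determine it for every $c>1$ when $k^c=\Omega(n)$: it is polylogarithmic. In particular, $\mathrm{polylog}(n)$ quantum queries distinguish distance $n^{0.99}$ from distance $n/6$, whereas classical algorithms need $\Omega(n^{0.495})$ queries. More generally, a distance $k\ge 1$ can be approximated within a factor $n^{o(1)}$ using $n^{1+o(1)}/k$ quantum queries.

We build on the classical method of Goldenberg, Kociumaka, Krauthgamer, and Saha [FOCS 2022], which samples blocks at all scales and separates the shift of a block from its local edits. We add two procedures that handle an unknown shift at polylogarithmic cost. Our bounds concern queries only, not running time.

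## 1 Introduction

The *edit distance* $\mathsf{ED}(X,Y)$ is the smallest number of insertions, deletions, and substitutions that turn a string $X$ into a string $Y$. Computing it exactly appears to require quadratic time [BI18]. A long series of approximation algorithms, including [AKO10, AN20, MR26], has recently reached factor $1+\varepsilon$ in almost-linear time [Ope26].

An algorithm that reads only a small part of the input must settle for a promise problem. In *$(\beta,\alpha)$-Gap Edit Distance*, the answer is YES if $\mathsf{ED}(X,Y)\le\beta$ and NO if $\mathsf{ED}(X,Y)>\alpha$. The usual choice is $(\beta,\alpha)=(k,k^c)$ for a constant $c>1$, and the quadratic gap $c=2$ has received the most attention [GKS19, KS20].

Classical algorithms face two obstacles. They need $\Omega(n/\alpha)$ queries to find any difference between the strings. They also need $\Omega(\sqrt\beta)$ queries to cope with an unknown shift, even for $\alpha=n/6$, as shown by Batu et al. [BEK+03]. Goldenberg, Kociumaka, Krauthgamer, and Saha [GKKS22] proved that non-adaptive algorithms pay the product of the two: their query complexity is $\tilde\Theta(n/k^{c-0.5})$. Adaptive algorithms do better for small $k$ [BCFN22, BCFK24]. Throughout, $\tilde O(\cdot)$ hides polylogarithmic factors and $\hat O(\cdot)$ hides factors $n^{o(1)}$.

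Less is known about quantum algorithms. Boroujeni et al. [BEG+21] gave a constant-factor approximation in subquadratic quantum time. Le Gall and Seddighin [LS22] approximated the distance of non-repetitive strings in time $\tilde O(\sqrt n)$. Gibney, Jin, Kociumaka, and Thankachan [GJKT24] computed a distance $k$ exactly with $\tilde O(\sqrt{nk})$ queries. Recently, Arunachalam, Chen, and Gilani [ACG26] studied smoothed instances. To our knowledge, no superpolynomial quantum speedup was known for worst-case edit distance.

**Technical Contributions.** Grover search reduces the first obstacle to $\sqrt{n/\alpha}$. This leaves two questions.

- Must a quantum algorithm pay a polynomial price for the second obstacle?
- What is the quantum query complexity of the quadratic gap problem?

| Queries | Model | Restrictions | Reference |
|---|---|---|---|
| $\tilde O(n/k^{c-0.5})$ | classical | | [GKKS22] |
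| $\hat O(n/k^c+n^{0.8}+k^4)$ | classical | | [BCFN22] |
| $\hat O(n/k+k^2)$ | classical | | [BCFK24] |
| $\tilde O(\sqrt{nk})$ | quantum | | [GJKT24] |
| $\tilde\Theta(\sqrt{n/k^c})$ | quantum | $c\ge2$ | Theorem 1.1 |
| $\tilde O(\sqrt n/k^{c-1})$ | quantum | $c<2$ | Theorem 1.1 |
| $\tilde O(n/k^c)$ | quantum | $k=n^{\Omega(1)}$ | Theorem 1.2 |

*Table 1: Query bounds for $(k,k^c)$-Gap Edit Distance.*

In Section 3, we answer the second question.

**Theorem 1.1** (Simplified version of Theorems 3.7 and 5.1). *Let $1\le k^c<n$. For every constant $c\ge2$, the quantum query complexity of $(k,k^c)$-Gap Edit Distance is $\tilde\Theta(\sqrt{n/k^c})$. For every constant $1<c<2$, it is $\tilde O(\sqrt n/k^{c-1})$.*

In Section 4, we answer the first question in the negative.

**Theorem 1.2** (Simplified version of Corollary 4.4). *For every constant $\varepsilon>0$ and all $\alpha\ge n^\varepsilon\beta$ with $\alpha\ge1$, the $(\beta,\alpha)$-Gap Edit Distance problem can be solved with $\tilde O(n/\alpha)$ quantum queries.*

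For $\alpha=n/6$ and $\beta=n^{1-2\varepsilon}$, this is polylogarithmic, while the classical complexity is $\Omega(n^{1/2-\varepsilon})$ [BEK+03]. The same construction also handles subpolynomial gaps.

**Theorem 1.3.** *With high probability, $\mathsf{ED}(X,Y)$ can be approximated within a factor $2^{O(\sqrt{\log n\log\log n})}$ using $\hat O\big(n/(1+\mathsf{ED}(X,Y))\big)$ quantum queries.*

**Open Questions.** For $1<c<2$ and $k^c$ polynomially smaller than $n$, our upper bounds do not match the lower bound $\Omega(\sqrt{n/k^c})$. We also make no claim about the number of gates, and it would be interesting to obtain a superpolynomial speedup in time.

**Related Work.** The multi-level sampling lemma and the alternation between a gap problem and a shifted problem come from [GKKS22]. Separating shifts from local edits goes back to [BEK+03]. The recursion in Section 4.3 follows the $\ell_1$ embedding of Ostrovsky and Rabani [OR07], and quantum fingerprints were introduced in [BCWW01].

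Ettinger and Høyer [EH00] showed that a single hidden shift can be found with logarithmically many quantum queries. Harrow, Lin, and Montanaro [HLM17] extended this to testing isomorphism under a group action, and Montanaro [Mon17] used hidden shifts for average-case pattern matching. Jin and Kociumaka [JK25] gave near-optimal classical testers for pattern matching. Edit distance involves many different shifts, nested within each other. The new ingredients here are Lemmas 3.5 and 4.1. They use standard tools: dissociated sets, the symmetric-subspace test, and the pretty good measurement [HW94].

## 2 Preliminaries

The input strings have length $n$ over an alphabet of size $n^{O(1)}$. We set $L=\lceil\log_2n\rceil+1$. For an integer interval $I$, we write $X[I]$ for the corresponding substring and $I+s$ for the translate of $I$. Every string is regarded as padded on both sides with a fixed symbol, so $X[I]$ is always defined. Thresholds may be real numbers.

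**Fact 2.1** (see [GKKS22, Section 2] for (a) and (b)).

- (a) If $|X|=|Y|$, then $\mathsf{ED}(X[I],Y[I])\le\mathsf{ED}(X,Y)$.
- (b) $\mathsf{ED}(X_1X_2,Y_1Y_2)\le\mathsf{ED}(X_1,Y_1)+\mathsf{ED}(X_2,Y_2)$.
- (c) $\mathsf{ED}(X[I],X[I+s])\le2|s|$.

**Fact 2.2.** *Let $|X|=|Y|$ and $k=\mathsf{ED}(X,Y)$. There are a non-decreasing function $e:\mathbb Z_{\ge0}\to[0..k]$ and shifts $s_i\in[-k..k]$ such that, for all $0\le i\le j$,*
$$\mathsf{ED}\big(X[i..j),\,Y[i+s_i..j+s_i)\big)\le2\big(e(j)-e(i)\big).$$

*Proof.* Take an optimal alignment and extend it by matching the padding. For each $i$, choose a point $(i,i+s_i)$ on it, and let $e(i)$ be the cost up to that point. Then $|s_i|\le k$. The string $X[i..j)$ is within distance $e(j)-e(i)$ of $Y[i+s_i..j+s_j)$. Correcting the right endpoint costs $|s_j-s_i|\le e(j)-e(i)$. ∎

A quantum query maps $|i,a\rangle$ to $|i,a\oplus X[i]\rangle$, and likewise for $Y$. All other operations are free. Algorithms err with probability at most $1/3$, which repetition reduces as needed. We defer measurements when an algorithm is used as a subroutine.

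A *preparer* for a unit vector $u$ is a unitary that maps $|0\rangle$ to $u$, with all work registers returned to $|0\rangle$. A *call* applies the preparer or its inverse, possibly controlled. On a space $\mathbb R^R\otimes\mathcal H$, the *rotation* by $g\in\mathbb Z_R$ is $U_g|j\rangle|z\rangle=|j-g\rangle|z\rangle$.

**Theorem 2.3** ([BHMT02]). *Given $\pi\in(0,1]$, one can decide whether an algorithm accepts with probability at most $\pi/4$ or at least $\pi/2$ using $O(\pi^{-1/2})$ calls to it.*

**Theorem 2.4.** *Suppose that a prepared state has component $w$ in a known subspace, and write $\|w\|=\sin\theta$.*

- *(a) [BHMT02] For odd $q$, one can prepare with $q$ calls a state whose component in that subspace is $\frac{\sin q\theta}{\sin\theta}\,w$.*
- *(b) [GSLW19, fixed-point amplification] If $\|w\|>1/2$, then $O(\log(1/\eta))$ calls prepare a vector within distance $\eta$ of $w/\|w\|$.*

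**Theorem 2.5** (Shadow tomography [Aar18]). *Given $M$ known two-outcome measurements and an unknown state of dimension $d$, all $M$ acceptance probabilities can be estimated within $\pm\xi$, with failure probability $\delta$, from $\mathrm{poly}(\log M,\log d,1/\xi,\log(1/\delta))$ copies of the state.*

**Theorem 2.6** ([GJKT24]). *For $k\ge1$, one can decide whether $\mathsf{ED}(X,Y)\le k$ with $\tilde O(\sqrt{nk})$ quantum queries.*

## 3 Optimal Algorithm for Large Gaps

### 3.1 Overview

If $X$ and $Y$ are far apart, then among the dyadic blocks of all lengths, many have a large distance. If they are close, then almost every block has few edits once it is shifted correctly. This is the idea of [GKKS22], and it leads to the following problem.

**Problem 3.1** ($(\beta,\gamma,\tau)$-Shifted Gap Edit Distance). The parameters satisfy $\beta\ge1$ and $0\le\gamma\le\beta\le\tau/6$, and $\gamma$ is an integer. Given $X$, $Y$, and an interval $I$, return YES if $\mathsf{ED}(X[I],Y[I+s])\le\gamma$ for some integer $s$ with $|s|\le\beta$. Return NO if $\mathsf{ED}(X[I],Y[I])>\tau$.

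We say that the gap problem has *overhead* $W$ if all instances of length $\ell\le n$ can be solved with $W\sqrt{\ell/\alpha}$ queries. For the shifted problem, the corresponding bound is $W\sqrt{|I|/\tau}$. Instances with $\ell\le\alpha$ or $|I|\le\tau$ need no queries.

Sections 3.2 and 3.3 are quantum versions of the two reductions of [GKKS22]. On their own, they give overhead $\tilde O(\sqrt\beta)$, the price of a Grover search over the shifts. Section 3.4 removes this price when $\gamma=0$.

### 3.2 From Gap Edit Distance to Shifted Gap Edit Distance

At *level* $p\in[0..\lceil\log_2\ell\rceil]$, we cut $[0..\ell)$ into $m_p=\lceil\ell/2^p\rceil$ *blocks* of length $2^p$, the last one possibly shorter. A block $I$ is *bad* if $\mathsf{ED}(X[I],Y[I])>\tau$.

**Lemma 3.2** ([GKKS22]). *If $\mathsf{ED}(X,Y)>\tau\ge1$, then all levels together contain at least $\mathsf{ED}(X,Y)/(2\tau)$ bad blocks.*

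*Proof.* The top block is bad, and blocks of length one are not. Descend from the top and stop at blocks that are not bad. The stopping blocks partition $[0..\ell)$, and each has distance at most $\tau$ and a bad parent. Every block has at most two children, so Fact 2.1(b) gives the bound. ∎

**Lemma 3.3.** *Let $\beta\ge1$, $6\beta\le\tau\le\alpha$, and $\gamma:=\lfloor32L\beta\tau/\alpha\rfloor\le\beta$. If the $(\beta,\gamma,\tau)$-shifted problem has overhead $W$, then the $(\beta,\alpha)$-gap problem has overhead $\tilde O(W)$.*

*Proof.* Put $\pi_p=\alpha/(2\tau Lm_p)\ge1/(2Ln)$. Consider the levels with $2^p>\tau$ and $\pi_p\le1$. For each of them, let $\mathcal A_p$ pick a uniformly random block and solve the shifted problem on it with error at most $1/(16Ln)\le\pi_p/8$. It accepts if the answer is NO.

Suppose that $\mathsf{ED}(X,Y)>\alpha$. By Lemma 3.2, some level has at least $\pi_pm_p$ bad blocks. This level satisfies $2^p>\tau$ and $\pi_p\le1$, and $\mathcal A_p$ accepts with probability at least $\pi_p/2$.

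Suppose that $\mathsf{ED}(X,Y)\le\beta$. By Fact 2.2, each level has at most $2\beta/(\gamma+1)\le\pi_pm_p/8$ blocks that are not YES-instances. Hence every $\mathcal A_p$ accepts with probability at most $\pi_p/4$.

We apply Theorem 2.3 to each level, with error $1/(3L)$, and return NO if some acceptance probability is large. Since $m_p\le2\ell/2^p$, level $p$ costs
$$\tilde O\Big(\sqrt{\tau m_p/\alpha}\cdot W\sqrt{2^p/\tau}\Big)=\tilde O\big(W\sqrt{\ell/\alpha}\big).\qquad∎$$

### 3.3 From Shifted Gap Edit Distance to Gap Edit Distance

**Lemma 3.4.** *Let $\gamma\ge1$. If the $(3\gamma,\tau/2)$-gap problem has overhead $W$, then the $(\beta,\gamma,\tau)$-shifted problem has overhead $\tilde O(W\sqrt{\beta/\gamma})$.*

*Proof.* Consider the $O(\beta/\gamma)$ multiples $s$ of $\gamma$ with $|s|\le\beta$. In a YES-instance, Fact 2.1(c) shows that one of them has $\mathsf{ED}(X[I],Y[I+s])\le3\gamma$. In a NO-instance, all of them have $\mathsf{ED}(X[I],Y[I+s])>\tau-2\beta\ge\tau/2$. Apply Theorem 2.3 to the algorithm that picks a random such $s$, solves the gap problem with error $n^{-2}$, and accepts on YES. ∎

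### 3.4 Shifted Gap Edit Distance for $\gamma=0$

We keep a set of candidate shifts and repeatedly halve their largest error. There may be many candidates, but logarithmically many of them generate all the others. The error vectors of these generators are short, so we can amplify them, and they determine the error of every candidate.

**Lemma 3.5.** *Let $S_0\subseteq\mathbb Z_R$ and $\varepsilon\in(0,1)$. Given preparers for $u,v\in\mathbb R^R\otimes\mathcal H$, one can decide whether $\min_{s\in S_0}\|u-U_sv\|^2$ is at most $\varepsilon$ or more than $4\varepsilon$ using $\varepsilon^{-1/2}\,\mathrm{polylog}(R\dim\mathcal H/\varepsilon)$ calls.*

*Proof.* Write $d(s)=\|u-U_sv\|$. We maintain a set $S\subseteq S_0$ and a number $\delta$ with two invariants:

- $d(s)\le\delta$ for all $s\in S$;
- $S$ contains every $s\in S_0$ with $d(s)\le\sqrt\varepsilon$.

Initially, $S=S_0$ and $\delta=2$. Each round replaces $\delta$ by $\delta'=\max(\delta/2,2\sqrt\varepsilon)$. We stop when $S$ is empty or $\delta=2\sqrt\varepsilon$, and report a small minimum exactly when $S$ is nonempty. It remains to implement one round.

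*Generators.* Fix $s_0\in S$. Let $\Lambda$ be a maximal subset of $S-s_0$ whose subset sums are all distinct. Then $r:=|\Lambda|\le\log_2R$. By maximality, every element of $S-s_0$ is a combination of $\Lambda$ with coefficients in $\{-1,0,1\}$. For $\lambda\in\Lambda\cup\{0\}$, define
$$w_\lambda=u-U_{s_0+\lambda}v,\qquad w=\frac1{2\sqrt{r+1}}\sum_\lambda|\lambda\rangle w_\lambda.$$
The first invariant gives $\|w\|\le\delta/2$.

With $v'=U_{s_0}v$, we have
$$v'-U_\lambda v'=w_\lambda-w_0,\qquad v'-U_{-\lambda}v'=-U_{-\lambda}(w_\lambda-w_0).$$
For $s\in S$, we telescope along the representation of $s-s_0$. This writes $u-U_sv=w_0+(v'-U_{s-s_0}v')$ as a sum of at most $2r+1$ terms of the form $\pm U_gw_\lambda$. Thus $u-U_sv=A_sw$ for a known operator $A_s$ of norm at most $a:=2(2r+1)\sqrt{r+1}$.

*Amplification.* Prepare a normalized version of $\sum_\lambda|\lambda\rangle\big(|0\rangle u-|1\rangle U_{s_0+\lambda}v\big)$ and apply a Hadamard gate to the middle qubit, which we call the flag. The component with flag $0$ is $w$. Let $q$ be the largest odd integer not exceeding $\max(1,1/\delta)$, so that $q\ge1/(3\delta)$. Theorem 2.4(a) turns this component into $\nu w$, where $0.9q\le\nu\le q$. Indeed, either $q=1$, or $q\theta\le\pi/4$ and hence $\sin q\theta\ge0.9\,q\theta$.

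*Estimation.* For $s\in S$, consider the measurement given by $A_s^\dagger A_s/a^2$ on flag $0$ and by zero on flag $1$. It accepts the amplified state with probability $\nu^2d(s)^2/a^2$. Put $p=(q\delta'/a)^2\ge1/(36a^2)$. The acceptance probability is at most $p/4$ if $d(s)\le\delta'/2$, and at least $0.81p$ if $d(s)>\delta'$.

Using Theorem 2.5, we estimate all these probabilities within $\pm p/5$, and we keep the shifts whose estimate is at most $p/2$. Since $\sqrt\varepsilon\le\delta'/2$, both invariants are preserved.

There are $O(1+\log(1/\varepsilon))$ rounds. Each uses polylogarithmically many copies, enough for a union bound over the rounds, and each copy costs $O(q)=O(\varepsilon^{-1/2})$ calls. ∎

**Lemma 3.6.** *The $(\beta,0,\tau)$-shifted problem has overhead $\tilde O(1)$.*

*Proof.* Let $I=[a..a+\ell)$ with $\ell>\tau$. Define $u=\ell^{-1/2}\sum_{j\in[0..\ell)}|j\rangle|X[a+j]\rangle$, and define $v$ from $Y$ in the same way. Then $\|u-U_sv\|^2=2H_s/\ell$, where $H_s$ is the Hamming distance between $X[I]$ and the cyclic rotation of $Y[I]$ by $s$.

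In a YES-instance, some $|s|\le\beta$ has $H_s\le|s|\le\tau/6$. In a NO-instance, every $|s|\le\beta$ has $H_s>\tau-2\beta\ge2\tau/3$. Apply Lemma 3.5 with $S_0=\{s:|s|\le\beta\}$ and $\varepsilon=\tau/(3\ell)$. ∎

### 3.5 Implementation

**Theorem 3.7.** *Let $h\ge1$ be a constant integer and let $J=192L$. If $\beta\ge1$ and $\alpha\ge4J^{h+2}\beta^{1+1/h}$, then $(\beta,\alpha)$-Gap Edit Distance can be solved with $\tilde O\big(\sqrt{n/\alpha}+\beta\sqrt n/\alpha\big)$ quantum queries.*

*Proof.* Let $\rho=\alpha/\beta$ and $r=\max\{1,\,4(J^{h+1}\beta/\rho)^{1/h}\}$. The hypothesis gives $r\le\rho/J^h$. Define
$$\beta_j=\beta\,(3/r)^j,\qquad\alpha_j=\alpha/(64Lr)^j,\qquad\text{so that}\quad\alpha_j/\beta_j=\rho/J^j.$$

For $j<h$, apply Lemma 3.3 to the $(\beta_j,\alpha_j)$-gap problem with $\tau=\alpha_j/(32Lr)$. This is allowed because $\tau/\beta_j\ge J^{h-j}/(32L)\ge6$ and $\gamma=\lfloor\beta_j/r\rfloor\le\beta_j$. If $\gamma=0$, Lemma 3.6 ends the recursion. Otherwise, $3\le3\gamma\le\beta_{j+1}$ and $\tau/2=\alpha_{j+1}$. Lemma 3.4 then reduces to the $(\beta_{j+1},\alpha_{j+1})$-gap problem and multiplies the overhead by $\tilde O(\sqrt r)$.

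For $j=h$, the choice of $r$ gives $\alpha_h>J\beta_h^2$. Lemma 3.3 with $\tau=6\beta_h$ therefore has $\gamma=0$, and Lemma 3.6 applies. The total overhead is $\tilde O(r^{h/2})=\tilde O(1+\beta/\sqrt\alpha)$. ∎

*Proof of the upper bounds in Theorem 1.1.* Choose $h>1/(c-1)$. Theorem 3.7 applies unless $k$ is polylogarithmic in $n$, in which case we use Theorem 2.6. The first term of the bound dominates for $c\ge2$, and the second for $c<2$. ∎

## 4 Improved Query Complexity for Large Distances

### 4.1 Overview

Lemma 3.5 requires the compared objects to be vectors that are close in Euclidean distance. To handle nested shifts, we therefore map each string separately to a vector, its *fingerprint*. The fingerprint of a block must forget small shifts.

Let $\Psi$ list the fingerprints of $R$ consecutive translates of a block. A small shift acts on $\Psi$ almost as a rotation, so the orbit sum $\sum_g(U_g\Psi)^{\otimes m}$ is almost unaffected by it. The state $\sum_g|g\rangle(U_g\Psi)^{\otimes m}$ is easy to prepare, but the label $g$ has to be erased. For general families of states, erasing a label takes $\Omega(\sqrt R)$ queries [AMRR11]. Here, however, the label can be recovered by comparison with fresh copies of $\Psi$. Section 4.2 makes this precise for all $\Psi$, including nearly periodic ones.

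Section 4.3 again samples all scales at once and gives each the same query budget. This time every block contributes an error due to its shift, so we need few blocks. As in [OR07], we fix the block length and vary the threshold.

### 4.2 Orbit States

**Lemma 4.1.** *For $R\ge2$, there is a map $\mathcal O$ from unit vectors of $\mathbb R^R\otimes\mathcal H$ to real unit vectors with the following properties.*

- *(a) $\|\mathcal O(\Psi)-\mathcal O(\Psi')\|\le O(\log^2R)\cdot\min_g\|\Psi-U_g\Psi'\|$.*
- *(b) If $|\langle\Psi,U_g\Psi'\rangle|\le1/2$ for all $g$, then $|\langle\mathcal O(\Psi),\mathcal O(\Psi')\rangle|\le1/2$.*
- *(c) $\mathcal O(\Psi)$ can be prepared within distance $\eta$ using $O(\log^2R\cdot\log(1/\eta))$ calls to a preparer for $\Psi$.*

*Proof.* Choose an even $m=O(\log R)$ with $R^2\cdot0.51^m\le0.001$. Let $q=2000m$ and $\theta=1/(q+1)$. We use $m$ *main* registers, each accompanied by $q$ *reference* registers. Define
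$$\Theta_g=(U_g\Psi)^{\otimes m},\qquad\sigma=\sum_g\Theta_g,\qquad\Gamma=\Psi^{\otimes mq}.$$
The vectors $\Theta_g$ and $\sigma$ occupy the main registers, and $\Gamma$ occupies the reference registers.

*Definition of the map.* Let $P$ be the projector onto the symmetric subspace of one main register and its $q$ references. Set
$$\Pi_g=\big((U_g\otimes I)\,P\,(U_{-g}\otimes I)\big)^{\otimes m},\qquad B=\sum_g\Pi_g,\qquad E=\sum_g\langle g|\otimes B^{-1/2}\Pi_g,$$
where $B^{-1/2}$ is taken on the range of $B$. These operators are real and do not depend on $\Psi$. The operator $EE^\dagger$ is a projector, so $\|E\|\le1$.

The projector $\Pi_g$ fixes $\Theta_g\otimes\Gamma$. Hence $E$ maps the unit vector $R^{-1/2}\sum_g|g\rangle\,\Theta_g\otimes\Gamma$ to $R^{-1/2}B^{-1/2}(\sigma\otimes\Gamma)$. Projecting the references onto $\Gamma$ leaves
$$\Phi(\Psi)=R^{-1/2}\,(I\otimes\langle\Gamma|)\,B^{-1/2}(\sigma\otimes\Gamma),$$
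which has norm at most $1$. We define $\mathcal O(\Psi)=\Phi(\Psi)/\|\Phi(\Psi)\|$.

**Claim.** *The unit vector $\hat\sigma=\sigma/\|\sigma\|$ satisfies $\langle\hat\sigma,\Phi(\Psi)\rangle\ge0.998$.*

To prove the claim, put $\kappa(g)=\langle\Psi,U_g\Psi\rangle$ and $Z=\sum_g\kappa(g)^m$. Since $m$ is even, $Z\ge1$. Moreover, $\|\sigma\|^2=RZ$.

The unit vector $z=\hat\sigma\otimes\Gamma$ lies in the range of $B$. By Jensen's inequality,
$$\langle\hat\sigma,\Phi(\Psi)\rangle=\sqrt Z\,\langle z,B^{-1/2}z\rangle\ge\sqrt{Z/\langle z,Bz\rangle}.\tag{1}$$

Symmetrizing $y\otimes\Psi^{\otimes q}$ moves $y$ to a uniformly random one of the $q+1$ registers. For unit vectors $x$ and $y$, this gives
$$\langle x\otimes\Psi^{\otimes q},\,P(y\otimes\Psi^{\otimes q})\rangle=\theta\langle x,y\rangle+(1-\theta)\langle x,\Psi\rangle\langle\Psi,y\rangle.$$
Taking $x=U_{a-g}\Psi$ and $y=U_{b-g}\Psi$, and summing over $g,a,b$, we obtain
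$$\langle z,Bz\rangle\le\frac1Z\sum_{a,b}\big(|\kappa(a)\kappa(b)|+\theta\big)^m.$$
The terms with $|\kappa(a)\kappa(b)|\le1/2$ sum to at most $R^2\cdot0.51^m\le0.001$. Every other term is at most
$$(1+2\theta)^m\kappa(a)^m\kappa(b)^m\le1.002\,\kappa(a)^m\kappa(b)^m.$$
The double sum is therefore at most $1.003Z^2$. Thus $\langle z,Bz\rangle\le1.003Z$, and (1) proves the claim.

In particular, $\|\Phi(\Psi)\|\ge0.998$ and $\|\mathcal O(\Psi)-\hat\sigma\|\le0.07$.

*Property (a).* Let $V_h$ apply $U_h$ to every reference register. The projector $P$ commutes with $U_h^{\otimes(q+1)}$, so $V_h\Pi_gV_h^{-1}=\Pi_{g-h}$. Hence $V_h$ commutes with $B$. Replacing $\Psi$ by $U_h\Psi$ leaves $\sigma$ unchanged and replaces $\Gamma$ by $V_h\Gamma$. It follows that $\Phi(U_h\Psi)=\Phi(\Psi)$.

Next, $\Phi(\Psi)$ is obtained by applying a fixed contraction to $m+mq$ copies of $\Psi$ and then taking inner products with $mq$ further copies. Exchanging the copies one at a time gives
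$$\|\Phi(\Psi)-\Phi(\Psi')\|\le(m+2mq)\,\|\Psi-\Psi'\|.$$
Normalization loses a factor of at most $3$. Together with the invariance, this proves (a).

*Property (b).* Both orbit sums have norm at least $\sqrt R$, so $|\langle\hat\sigma,\hat\sigma'\rangle|\le R\,2^{-m}\le0.001$. Hence $|\langle\mathcal O(\Psi),\mathcal O(\Psi')\rangle|\le0.001+2\cdot0.07<1/2$.

*Property (c).* Prepare $R^{-1/2}\sum_g|g\rangle\,\Theta_g\otimes\Gamma$. Apply a unitary dilation of $E$, which needs no calls. Then apply the inverse preparer to each reference register. This uses $m+2mq$ calls. The component in which all registers except the main ones are zero equals $\Phi(\Psi)$. Theorem 2.4(b) completes the proof. ∎

### 4.3 Fingerprints for Edit Distance

**Definition 4.2.** An *$(\alpha,D)$-fingerprint* for length $\ell$ maps each string $X$ of length $\ell$ to a real unit vector $f(X)$ so that, for all $X$ and $Y$:

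- (F1) $\|f(X)-f(Y)\|^2\le D\cdot\mathsf{ED}(X,Y)/\alpha$;
- (F2) if $\mathsf{ED}(X,Y)>\alpha$, then $|\langle f(X),f(Y)\rangle|\le1/2$.

**Theorem 4.3.** *Let $b\ge2$ and $h\ge1$ be integers with $\ell:=b^h\le n^2$. For every $\alpha\ge1$, there is an $(\alpha,\,b\log^{O(h)}n)$-fingerprint for length $\ell$ that can be prepared within distance $1/100$ using $(\ell/\alpha)\log^{O(h)}n$ queries.*

*Proof.* We proceed by induction on $h$, starting from $h=0$ and treating all $\alpha\ge1$ simultaneously. Let $D_h$ denote the resulting value of $D$, and let $W_h\,\ell/\alpha$ bound the number of queries. We account for the error $\eta$ of Lemma 4.1(c) at the end.

*Base cases.* If $\ell\le\alpha$, let $f$ be constant. This covers $h=0$. Otherwise, if $\alpha\le20b$, let
$$f(X)=\Big(\ell^{-1/2}\sum_j|j\rangle|X[j]\rangle\Big)^{\otimes\lceil\ell/\alpha\rceil}.$$
Strings at Hamming distance $H$ have inner product $(1-H/\ell)^{\lceil\ell/\alpha\rceil}$. This gives (F2), because $H\ge\mathsf{ED}(X,Y)$. It also gives (F1) with $D=2\alpha\le40b$, because $\|f(X)-f(Y)\|^2\le2$ and distinct strings have distance at least $1$. The cost is at most $2\ell/\alpha$.

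*Construction.* Assume now that $20b<\alpha<\ell$. Let $w=\ell/b$ and $I_i=[iw..(i+1)w)$ for $i\in[0..b)$. Let $T$ consist of the powers of two $t$ with $\alpha/(20b)<t\le\min(\alpha,w)$. Then $|T|=O(\log n)$, and every $t\in T$ is at least $2$.

For $t\in T$, let $f_t$ be the $(t,D_{h-1})$-fingerprint for length $w$. Put $c_t=\lceil40bt/\alpha\rceil\le60bt/\alpha$, and define
$$\Psi_{i,t}(X)=t^{-1/2}\sum_{x\in[0..t)}|x\rangle\,f_t(X[I_i+x]),$$
$$f(X)=\bigotimes_{t\in T}\Big(b^{-1/2}\sum_{i\in[0..b)}|i\rangle\,\mathcal O(\Psi_{i,t}(X))\Big)^{\otimes c_t},$$
where $\mathcal O$ is the map of Lemma 4.1 for $R=t$.

*Property (F2).* Let $d_i=\mathsf{ED}(X[I_i],Y[I_i])\le w$, and let $N_t$ count the blocks with $d_i>5t$. For such a block, Fact 2.1(c) gives $\mathsf{ED}(X[I_i+x],Y[I_i+x'])>t$ for all $x,x'\in[0..t)$. By (F2) for $f_t$, we get $|\langle\Psi_{i,t}(X),U_g\Psi_{i,t}(Y)\rangle|\le1/2$ for all $g$. Lemma 4.1(b) now yields
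$$|\langle f(X),f(Y)\rangle|\le\prod_{t\in T}\Big(1-\frac{N_t}{2b}\Big)^{c_t}\le\exp\Big(-\frac{20}\alpha\sum_{t\in T}tN_t\Big).\tag{2}$$

Suppose that $\mathsf{ED}(X,Y)>\alpha$. Then $\sum_id_i>\alpha$, so the blocks with $d_i>\alpha/(2b)$ have total distance more than $\alpha/2$. For each of them, take the largest power of two $t$ with $5t<d_i$ and $t\le\alpha$. It satisfies $t\ge\min(d_i/10,\alpha/2)$ and belongs to $T$. Hence $\sum_ttN_t\ge\alpha/20$, and (2) is at most $\exp(-1)<1/2$.

*Property (F1).* Let $k=\mathsf{ED}(X,Y)$ and apply Fact 2.2. Put $e_i=e(iw+2w)-e(iw)$, so that $\sum_ie_i\le2k$. Fix $i$ and let $s=s_{iw}$. By Facts 2.2 and 2.1(a),
$$\mathsf{ED}(X[I_i+x],Y[I_i+x+s])\le2e_i\qquad\text{for all }x\in[0..w).$$
At most $|s|\le k$ values $x\in[0..t)$ have $x+s\notin[0..t)$. Using the trivial bound for these values and (F1) for $f_t$ for the others, we get
$$\|\Psi_{i,t}(X)-U_s\Psi_{i,t}(Y)\|^2\le\frac{4k+2D_{h-1}e_i}t.$$
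By Lemma 4.1(a), applying $\mathcal O$ multiplies this bound by at most $A=O(\log^4n)$.

Squared distances of real unit vectors are subadditive under tensor products, because $1-xy\le(1-x)+(1-y)$ for $x,y\in[-1,1]$. Therefore,
$$\|f(X)-f(Y)\|^2\le\sum_{t\in T}\frac{c_t}b\sum_iA\,\frac{4k+2D_{h-1}e_i}t\le240\,|T|\,A\,(b+D_{h-1})\,\frac k\alpha.$$
Thus $D_h\le O(\log^5n)\,(b+D_{h-1})$, which solves to $D_h\le b\log^{O(h)}n$.

*Complexity analysis.* The indices $i$ and $x$ affect only the addresses of the queries. Preparing $f_t(X[I_i+x])$ in superposition over $i$ and $x$ therefore costs $O(W_{h-1}w/t)$ queries. With $M=O(\log^2n\cdot\log(1/\eta))$, the total cost is
$$\sum_{t\in T}c_t\cdot M\cdot O(W_{h-1}w/t)=O(|T|\,M\,W_{h-1})\cdot\ell/\alpha.$$

It remains to choose $\eta$. A circuit that prepares a vector within distance $\eta$ is within $\eta$, in operator norm, of an exact preparer, up to a constant factor. Each level of the recursion makes $n^{O(1)}$ calls to the level below, so the final error is at most $n^{O(h)}\eta$. It suffices to take $\eta=n^{-\Theta(h)}$. Since $h=O(\log n)$, we get $M=O(\log^4n)$ and $W_h\le\log^{O(h)}n$. ∎

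### 4.4 Corollaries

**Corollary 4.4.** *There is a constant $C$ such that the following holds for all integers $1\le h\le\log_2n$. If $\alpha\ge1$ and $\alpha\ge\beta\,n^{1/h}\log^{Ch}n$, then $(\beta,\alpha)$-Gap Edit Distance can be solved with $(n/\alpha)\log^{O(h)}n$ quantum queries.*

*Proof.* Let $b=\lceil n^{1/h}\rceil$. Pad both strings to length $b^h\le2^hn\le n^2$, which preserves their distance by Fact 2.1. For a large enough $C$, the fingerprint of Theorem 4.3 has $D\beta/\alpha\le1/2$. Then $\langle f(X),f(Y)\rangle$ is at least $3/4$ in a YES-instance and at most $1/2$ in a NO-instance. A constant number of Hadamard tests distinguishes these cases. ∎

Theorem 1.2 follows by taking a constant $h>1/\varepsilon$.

*Proof of Theorem 1.3.* Take $h=\lceil\sqrt{\log n/\log\log n}\rceil$. Then $F:=n^{1/h}\log^{Ch}n=2^{O(\sqrt{\log n\log\log n})}$. For $\alpha=n/2,n/4,\ldots$, as long as $\alpha\ge1$, solve the $(\alpha/F,\alpha)$-gap problem with error $n^{-2}$. At the first NO, output $2\alpha$.

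If all answers are correct, then $\alpha/F<\mathsf{ED}(X,Y)\le2\alpha$ at that point. The costs grow geometrically, so their sum is $\hat O(n/\mathsf{ED}(X,Y))$. If no answer is NO, then $\mathsf{ED}(X,Y)\le1$, and we read both strings. ∎

## 5 Matching Lower Bounds

Both bounds in this section use standard arguments. Let $1\le\alpha<n$, and put $a=\lfloor\alpha\rfloor+1$ and $m=\lfloor n/a\rfloor=\Omega(n/\alpha)$. For $z\in\{0,1\}^m$, let $Y_z$ repeat each bit of $z$ exactly $a$ times, followed by zeros up to length $n$. If $z$ and $z'$ have different numbers of ones, then $\mathsf{ED}(Y_z,Y_{z'})\ge a>\alpha$, since one edit changes the number of ones by at most one.

**Theorem 5.1.** *For all $0\le\beta\le\alpha$, the $(\beta,\alpha)$-Gap Edit Distance problem requires $\Omega(\sqrt{n/\alpha})$ quantum queries.*

*Proof.* The pair $(0^n,Y_z)$ is a YES-instance if $z=0^m$ and a NO-instance otherwise. A query to $Y_z$ can be simulated by a query to $z$. Computing the OR of $m$ bits requires $\Omega(\sqrt m)$ quantum queries [BBBV97]. ∎

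This completes the proof of Theorem 1.1. Finally, the factor $\ell/\alpha$ in Theorem 4.3 is necessary, so improving Theorem 1.2 by a polynomial factor will require more than comparing two fingerprints.

**Proposition 5.2.** *Preparing a map with property (F2) for length $n$, within distance $1/100$, requires $\Omega(n/\alpha)$ queries.*

*Proof.* We use the adversary method [Amb02]. Let $\psi_z$ be the current state on input $Y_z$, and let $z^j$ denote $z$ with bit $j$ flipped. Consider the sum $\sum_{z,j}\mathrm{Re}\langle\psi_z,\psi_{z^j}\rangle$. It starts at $m2^m$ and, by (F2), ends below $0.6\,m2^m$.

Let $P_j$ project onto queries to the $j$th block of length $a$. One query changes the term $(z,j)$ by at most
$$2\,\|P_j\psi_z\|\,\|P_j\psi_{z^j}\|\le\|P_j\psi_z\|^2+\|P_j\psi_{z^j}\|^2.$$
It therefore changes the whole sum by at most $2\cdot2^m$. At least $m/5$ queries are needed. ∎
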